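\documentclass[10pt]{amsart}
\usepackage{amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{ques}[theorem]{Question}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\N}{\mathbb{N}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\bM}{\mathbf{M}}
\newcommand{\bL}{\mathbf{L}}
\newcommand{\sd}{\mathbin{\triangle}}
\newcommand{\Aut}{{\rm Aut}}

\begin{document}

\title[Conjugacy of mixing transformations is complete]{The conjugacy relation of mixing measure-preserving transformations is a complete orbit equivalence relation}
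\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that every orbit equivalence relation of a Polish group action is Borel reducible to the isomorphism relation of mixing measure-preserving transformations of any prescribed entropy. This proves a conjecture of Sabok and gives the optimal form of a theorem of Peng, which rules out classification by actions of TSI groups. The proof also shows that every Polish group is a quotient of a closed subgroup of the unitary group, which answers a question of Kechris.
\end{abstract}

\maketitle

\section{Introduction}

Two classical theorems solve the isomorphism problem for special classes of measure-preserving transformations (MPTs). Halmos and von Neumann \cite{HvN} classified ergodic transformations with discrete spectrum by their eigenvalues, and Ornstein \cite{Ornstein} classified Bernoulli shifts by their entropy. Descriptive set theory gives a way to measure the difficulty of the general problem.

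An equivalence relation $E$ on a standard Borel space is \textbf{Borel reducible} to another such relation $F$, written $E\leq_B F$, if some Borel map $f$ satisfies
$$
x_1Ex_2\iff f(x_1)Ff(x_2).
$$
An \textbf{orbit equivalence relation} is one induced by a Borel action of a Polish group. It is \textbf{complete} if all orbit equivalence relations are Borel reducible to it. Examples are isomorphism of separable $C^*$-algebras \cite{Sabok} and homeomorphism of compact metric spaces \cite{Zielinski}.

Hjorth \cite{Hjorth} showed that ergodic MPTs cannot be classified by countable structures, and Foreman and Weiss \cite{FW} showed that the conjugacy action on them is turbulent. Foreman, Rudolph and Weiss \cite{FRW} proved that their isomorphism relation is not Borel. Gerber and Kunde \cite{GK} proved the same for mixing transformations of zero entropy. Isomorphism of countable graphs (Foreman) and unitary equivalence of normal operators (Kechris and Tucker-Drob) are both Borel reducible to isomorphism of MPTs; see \cite[Theorems 56 and 58]{Foreman}. Sabok predicted that the complexity is as high as it can be (see \cite[Conjecture 4.1 and Question 1.17]{Open}, and \cite[Conjecture 1.1]{Peng} for the form below).

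\begin{conjecture}\label{conj}
(Sabok) Isomorphism of ergodic MPTs is a complete orbit equivalence relation.
\end{conjecture}

Le Ma\^{i}tre \cite{Open} proposed a test of the conjecture: a complete relation cannot be reduced to an action of a \textbf{TSI group}, that is, a Polish group with a compatible two-sided invariant metric. Peng \cite[Theorem 3.4]{Peng} proved that isomorphism of ergodic MPTs admits no such reduction. He also proved that the conjugacy action is nevertheless not unbalanced in the sense of Allison and Panagiotopoulos \cite{AP}. We replace his non-reducibility theorem by the exact complexity.

\begin{theorem}\label{main}
For every $h\in[0,\infty]$, isomorphism of mixing MPTs of entropy $h$ is a complete orbit equivalence relation. In particular, Conjecture \ref{conj} holds, and the conjugacy action of $\Aut(X,\mu)$ on itself induces a complete orbit equivalence relation.
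\end{theorem}

The topological counterpart, for minimal compact systems, was obtained recently by Dai, Deng, Shi, Wu and Yang \cite{Dai}. The measurable problem has an additional difficulty. The group $\Aut(X,\mu)$ embeds in the unitary group $U(\ell^2)$, which is not a universal Polish group. Ding, Li and Peng \cite{DLP} showed that some non-universal group induces a complete relation, but this was not known for $U(\ell^2)$. It would follow from a positive answer to the next question.

\begin{ques}\label{Q}
(Kechris; see \cite{GP}) Is every Polish group a topological quotient of a closed subgroup of $U(\ell^2)$?
\end{ques}

Gao and Pestov \cite{GP} gave a positive answer for abelian groups. Our construction gives it in general.

\begin{theorem}\label{quot}
Every Polish group is a topological quotient of a closed subgroup of $U(\ell^2)$.
\end{theorem}

The proof of Theorem \ref{main} has two independent halves. In Section \ref{sec:color} we reduce an arbitrary orbit equivalence relation to an equivalence of colorings of a countable set. Two colorings are equivalent when they differ by a permutation satisfying a summability condition. In Sections \ref{sec:quad} and \ref{sec:mix} we code a coloring by a compact abelian extension of one fixed Gaussian system. Quadratic cocycles record the colors, and one linear term records the summability condition.

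Several tools are borrowed. The approximate back-and-forth argument is in the style of metric Fra\"{i}ss\'{e} theory \cite{BY}, and our gluing of patterns is modeled on gated amalgams of median graphs \cite{BC}. The use of the kernel $e^{-d}$ goes back to Schoenberg \cite{Schoenberg}. Circle extensions of Gaussian systems by linear cocycles were studied by Lema\'{n}czyk, Lesigne and Skrenty \cite{LLS}. Lemma \ref{riesz} is the classical singularity argument for Riesz products \cite{Peyriere,Zygmund}.

\section{Preliminaries}

\subsection{Transformations}
Let $(X,\mu)$ be a standard atomless probability space. The weak topology on $\Aut(X,\mu)$ is the topology of pointwise convergence of the Koopman operators $U_TF=F\circ T$. For a finite measure $\tau$ on the unit circle $\T$ we write $\hat\tau(n)=\int z^n\,d\tau$. The \textbf{spectral measure} $\tau_F$ of $F\in L^2(X)$ is given by $\hat\tau_F(n)=\langle U_T^nF,F\rangle$. For any measure $\nu$ on $\T$, the functions with $\tau_F\ll\nu$ form a closed subspace. Its orthogonal complement consists of the functions with $\tau_F\perp\nu$.

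We use three standard facts on the entropy of ergodic transformations (see \cite{Glasner}).
\begin{enumerate}
\item[(E1)] A function with singular spectral measure is measurable with respect to the Pinsker factor (Rokhlin--Sinai).
\item[(E2)] A compact group extension has the same entropy as its base.
\item[(E3)] If $T$ has zero entropy and $R$ is a Bernoulli shift, then the Pinsker factor of $T\times R$ is $T$.
\end{enumerate}

\subsection{The summable ideal and colorings}
Let $\N=\{0,1,\dots\}$ and $\Omega=\N\times\N$. We call the elements of $\Omega$ \textbf{coordinates} and give $(n,i)$ the \textbf{weight} $2^{-n}$. Let $\I$ be the set of subsets of $\Omega$ of finite total weight, and let $d(u,v)$ be the weight of $u\sd v$. Then $(\I,d)$ is a complete metric space in which the finite sets are dense.

Let $Q$ be the set of finite subsets of $\N$, with the metric $|p\sd q|$. We identify $u\in\I$ with its sequence of sections $(u_n)\in Q^\N$, so that $d(u,v)=\sum_n2^{-n}|u_n\sd v_n|$. Let $\cS=\bigcup_{n\geq1}Q^n$ be the countable set of nonempty words over $Q$, and write $u|n=(u_0,\dots,u_{n-1})$. The map $u\mapsto u|n$ is locally constant on $\I$.

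Let $\A$ be the group of sequences $\Theta=(\theta_n)$ of bijective isometries of $Q$ such that
\begin{equation}\label{summable}
\sum_n2^{-n}|\theta_n(\emptyset)|<\infty .
\end{equation}
It acts on $\I$ by the isometries $\Theta(u)=(\theta_n(u_n))_n$, and on $\cS$ by the same formula. If $\sigma$ is a weight-preserving permutation of $\Omega$ and $c\in\I$, then $u\mapsto c\sd\sigma(u)$ is given by an element of $\A$.

\begin{definition}
A \textbf{coloring} is a function $\beta:\cS\to[1,2]$. We write $\beta\sim\beta'$ if $\beta'\circ\Theta=\beta$ for some $\Theta\in\A$.
\end{definition}

\begin{claim}\label{kernel}
If $u_1,\dots,u_k$ are distinct finite subsets of $\Omega$, then the matrix $(e^{-d(u_i,u_j)})_{i,j}$ is strictly positive definite.
\end{claim}
\begin{proof}
It is a principal submatrix of a Kronecker product of finitely many matrices $\left(\begin{smallmatrix}1&r\\r&1\end{smallmatrix}\right)$ with $0<r<1$, one for each coordinate that occurs.
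\end{proof}

\subsection{A Riesz product}
Put $\alpha_k=(k+1)^{-1/2}$ for $k\geq1$. Throughout the paper, $\nu$ is the Riesz product $\prod_{k\geq1}(1+\alpha_k\cos4^kt)\,\frac{dt}{2\pi}$, where $z=e^{it}$ (see \cite[Chapter V]{Zygmund}). It is the probability measure with
$$
\hat\nu\Big(\sum_k\varepsilon_k4^k\Big)=\prod_k(\alpha_k/2)^{|\varepsilon_k|}\qquad(\varepsilon_k\in\{-1,0,1\},\ \text{finitely many nonzero})
$$
and all other Fourier coefficients zero.

The measure $\nu$ is invariant under $z\mapsto\bar z$. We have $\hat\nu(n)\to0$ as $|n|\to\infty$, so $\nu$ is atomless. By approximation with trigonometric polynomials,
\begin{equation}\label{rajchman}
\int z^n\psi\,d\nu\to0\quad\text{for all }\psi\in L^1(\nu).
\end{equation}
Also, $\nu$ has full support. Indeed, for each $k$ it is the product of a strictly positive polynomial and a probability measure invariant under rotation by $2\pi4^{-k-1}$.

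\begin{lemma}\label{riesz}
The measure $\nu$ is singular to $\nu^{*r}$ for every $r\geq2$. It is also singular to every finite positive measure $\tau$ with $\hat\tau(n)=O(|n|^{-1/4})$, in particular to Lebesgue measure.
\end{lemma}
\begin{proof}
Let $\tau$ be any of these measures. Then
$$
C=\sum_{k\neq l}\alpha_k\alpha_l|\hat\tau(4^k-4^l)|<\infty.
$$
For $\tau=\nu^{*r}$ this holds because $\sum\alpha_k^3<\infty$. In the other case it holds because $|4^k-4^l|\geq4^{\max(k,l)-1}$.

Put $s_N=\sum_{k\leq N}\alpha_k^2$, so $s_N\to\infty$, and put $R_N(z)=2s_N^{-1}\sum_{k\leq N}\alpha_kz^{4^k}$. The functions $z^{4^k}-\alpha_k/2$ are orthogonal in $L^2(\nu)$ and have norm at most $1$. Hence
$$
\|R_N-1\|^2_{L^2(\nu)}\leq\frac4{s_N},\qquad \|R_N\|^2_{L^2(\tau)}\leq\frac{4(s_N\tau(\T)+C)}{s_N^2}.
$$
So a subsequence of $(R_N)$ tends to $1$ $\nu$-almost everywhere and to $0$ $\tau$-almost everywhere.
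\end{proof}

\subsection{Gaussian systems}\label{sec:gauss}
Let $\cH$ be a separable real Hilbert space with complexification $\cH_{\mathbb C}$. Put
$$
\cK=\{f\in L^2(\T,\nu;\cH_{\mathbb C})\mid f(\bar z)=\overline{f(z)}\},\qquad (Vf)(z)=zf(z).
$$
Then $\cK$ is a real Hilbert space with complexification $L^2(\T,\nu;\cH_{\mathbb C})$, and $V$ is an orthogonal operator on $\cK$. We regard vectors of $\cH$ as constant functions in $\cK$.

We recall the Gaussian construction (see \cite{CFS,Janson}). There are a standard atomless probability space $B$ and a linear isometry $f\mapsto Z(f)$ from $\cK$ into $L^2(B)$, such that the $Z(f)$ are centered real Gaussian variables which generate the $\sigma$-algebra. The functions $e^{iZ(f)}$ span a dense subspace of $L^2(B)$.

Each orthogonal operator $O$ on $\cK$ gives a unique transformation $\tilde O$ of $B$ with $Z(f)\circ\tilde O=Z(Of)$. We put $T_0=\tilde V$. If $O$ commutes with $V$, then $\tilde O$ commutes with $T_0$.

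Finally, $L^2(B)$ is the orthogonal sum of the constants and the \textbf{chaoses} of orders $r\geq1$. The first chaos is $Z(\cK)+iZ(\cK)$. For $T_0$, every function in the $r$-th chaos has spectral measure absolutely continuous with respect to $\nu^{*r}$.

\section{Every orbit equivalence relation is reducible to colorings}\label{sec:color}

\begin{theorem}\label{color}
Every orbit equivalence relation is Borel reducible to $\sim$.
\end{theorem}

By \cite[Theorem 5.2.1]{BK}, it suffices to treat a continuous action of a Polish group $G$ on a Polish space $Y$. Fix a compatible right-invariant metric $\rho<1$ on $G$, and a countable dense set $D\subset G$ containing $1_G$. Fix also a compatible metric on $Y$ and a countable base $\mathcal B$ of $Y$ with $Y\in\mathcal B$.

To each $y\in Y$ we will attach a subset of $\I$ with a Lipschitz map into $G$. Up to $\A$, the induced map into $Y$ will depend only on the orbit of $y$.

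\begin{definition}
A \textbf{$y$-pattern} is a tuple $\bM=(H,M,\gamma,W)$. Here $H\subset\Omega$, $M$ is a family of finite subsets of $H$ with $\emptyset\in M$, and $\gamma:M\to G$ and $W:H\to\mathcal B$ are maps such that
\begin{enumerate}
\item[(P1)] $\rho(\gamma(u),\gamma(v))<d(u,v)$ for all distinct $u,v\in M$;
\item[(P2)] $\gamma(u)y\in W(j)$ whenever $j\in u\in M$.
\end{enumerate}
We call $\gamma(u)$ the \textbf{label} of the point $u$ and $W(j)$ the \textbf{tag} of $j$. The pattern is \textbf{finite} if $H$ is finite.
\end{definition}

We need three notions for patterns.

\begin{itemize}
\item A point $c\in M$ is \textbf{free} if $W(j)=Y$ for all $j\in c$. In that case $\bM^c$ is the pattern with the same coordinates and tags, whose points are the sets $u\sd c$ for $u\in M$, with labels $\gamma(u)$. Freeness ensures (P2).
\item A finite set $F\subset H$ is a \textbf{face} of $\bM$ if $u\cap F\in M$ for all $u\in M$. Then $\bM|F$ is the finite pattern obtained by keeping the coordinates in $F$ and the points contained in $F$.
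\item An \textbf{$\epsilon$-match} between two finite patterns is a bijection $\sigma$ between their sets of coordinates which preserves weights and tags, maps the points of the first onto the points of the second, and is such that the labels of $u$ and $\sigma(u)$ are always at distance less than $\epsilon$.
\end{itemize}

\begin{definition}\label{saturated}
A $y$-pattern $\bM=(\Omega,M,\gamma,W)$ is \textbf{saturated} if $\Omega$ is the union of an increasing sequence of faces $H_m$ and the following extension property holds.

Let $c\in M$ be free and let $F$ be a face of $\bM^c$. Let $\bL$ be a finite $y$-pattern with a face $E$, and let $\sigma$ be a $2^{-n}$-match from $\bL|E$ to $\bM^c|F$. Then for every $\epsilon>0$ there are a free $c^+\in M$ with $d(c,c^+)\leq2^{-n}$, a face $F^+$ of $\bM^{c^+}$, and an $\epsilon$-match $\sigma^+$ from $\bL$ to $\bM^{c^+}|F^+$ which extends $\sigma$.
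\end{definition}

Thus an error in the labels can be corrected, at the cost of moving the center $c$ by a comparable amount.

\begin{lemma}\label{exist}
For each $y$ there is a saturated $y$-pattern $\bM_y$ with $\gamma(\emptyset)=1_G$. It is the increasing union of finite patterns $\bM_m$, each of which is a Borel function of $y$ with countable range.
\end{lemma}

\begin{proof}
A \textbf{request} is a tuple $(c,F,\bL,E,\sigma,n)$ of finite objects of the kinds appearing in Definition \ref{saturated}, where the labels of $\bL$ lie in $D$. There are countably many requests. List them, independently of $y$, so that each appears infinitely often.

We construct $\bM_m=(H_m,M_m,\gamma,W)$ so that $H_m$ is a face of $\bM_{m+1}$ and $\bM_{m+1}|H_m=\bM_m$. Start with $H_0=\emptyset$, $M_0=\{\emptyset\}$ and $\gamma(\emptyset)=1_G$. Call the $m$-th request \textbf{applicable} if it satisfies the hypotheses of the extension property with $\bM_m$ in place of $\bM$. If it is not applicable, put $\bM_{m+1}=\bM_m$.

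Suppose it is applicable, and write $\bL=(H_L,L,\gamma_L,W_L)$. Let $t$ be the first coordinate of weight $2^{-n}$ outside $H_m$. Extend $\sigma$ to a weight-preserving injection $\sigma^+$ on $H_L$, sending $H_L\setminus E$ in order to the first available coordinates outside $H_m\cup\{t\}$. Put
$$
c^+=c\cup\{t\},\qquad F^+=\sigma^+(H_L),\qquad H_{m+1}=H_m\cup\{t\}\cup F^+,
$$
$$
M_{m+1}=M_m\cup\{c^+\sd\sigma^+(u)\mid u\in L\}.
$$
The new points are exactly those which contain $t$. Give $c^+\sd\sigma^+(u)$ the label $\gamma_L(u)$. Put $W(t)=Y$, and $W(\sigma^+(j))=W_L(j)$ for $j\in H_L\setminus E$.

\begin{claim}\label{amalgam}
The tuple $\bM_{m+1}$ is a $y$-pattern with face $H_m$, and $\bM_{m+1}|H_m=\bM_m$. The point $c^+$ is free, $F^+$ is a face of $\bM_{m+1}^{c^+}$, and $\sigma^+$ is a label-preserving match from $\bL$ to $\bM_{m+1}^{c^+}|F^+$.
\end{claim}
\begin{proof}
The point $c^+$ is new (take $u=\emptyset$) and all its coordinates have tag $Y$. Let $p=c^+\sd\sigma^+(u)$ be any new point. A coordinate of $p$ either lies in $c^+$, or is $\sigma^+(j)$ for some $j\in u$ and has tag $W_L(j)$. This gives (P2).

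Condition (P1) is clear for two old points and for two new points. Let $v\in M_m$ and let $p$ be as above. Since $F$ is a face of $\bM_m^c$ and $\sigma$ is a match, we have
\begin{equation}\label{gate}
(v\sd c)\cap F=\sigma(u_0)\quad\text{for some }u_0\in L\text{ with }u_0\subset E.
\end{equation}
Put $v_0=c\sd\sigma(u_0)\in M_m$ and $p_0=c^+\sd\sigma(u_0)$. The three sets
$$
v\sd v_0\subset H_m\setminus F,\qquad v_0\sd p_0=\{t\},\qquad p_0\sd p=\sigma^+(u_0\sd u)\subset F^+
$$
are pairwise disjoint. Therefore
\begin{align*}
\rho(\gamma(v),\gamma(p))&\leq\rho(\gamma(v),\gamma(v_0))+\rho(\gamma(v_0),\gamma_L(u_0))+\rho(\gamma_L(u_0),\gamma_L(u))\\
&<d(v,v_0)+2^{-n}+d(u_0,u)=d(v,p).
\end{align*}
This proves (P1).

Next, $p\cap H_m=c\sd\sigma(u\cap E)\in M_m$, because $E$ is a face of $\bL$. No new point is contained in $H_m$. So $H_m$ is a face and $\bM_{m+1}|H_m=\bM_m$.

Finally, $p\sd c^+=\sigma^+(u)\subset F^+$ for a new point $p$. For an old point $v$, the set $v\sd c^+$ contains $t\notin F^+$, and $(v\sd c^+)\cap F^+=\sigma^+(u_0)$ by (\ref{gate}). This gives the assertions about $F^+$ and $\sigma^+$.
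\end{proof}

Let $\bM=\bM_y$ be the union of the $\bM_m$. For each $n$, the request with $c=F=E=\emptyset$ and $\bL=\bM_0$ is always applicable. Hence $\bigcup_mH_m=\Omega$. Each $H_m$ is a face of $\bM$, with $\bM|H_m=\bM_m$.

If $c\in M$ is free and $c\cup F\subset H_m$, then
$$
(v\sd c)\cap F=((v\cap H_m)\sd c)\cap F\qquad(v\in M).
$$
So $F$ is a face of $\bM^c$ if and only if it is a face of $\bM_m^c$, and then $\bM^c|F=\bM_m^c|F$.

Now take data as in Definition \ref{saturated}. The conditions on the labels of $\bL$ are finitely many and open. We can therefore move these labels into $D$ by less than $\epsilon$, keeping $\bL$ a $y$-pattern and $\sigma$ a $2^{-n}$-match. The resulting request is applicable at all sufficiently late stages at which it is listed. Claim \ref{amalgam} and the preceding paragraph give the extension property.

Given $\bM_m$, applicability depends on $y$ only through finitely many conditions of the form $gy\in W$. The last assertion of the lemma follows by induction.
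\end{proof}

Let $\bM$ be a saturated $y$-pattern. Write $\overline M$ for the closure of $M$ in $\I$, and $\overline G$ for the completion of $(G,\rho)$. By (P1), $\gamma$ extends to a $1$-Lipschitz map $\bar\gamma:\overline M\to\overline G$.

\begin{lemma}\label{unique}
If $\bM$ and $\bM'$ are saturated $y$-patterns, then there is $\Theta\in\A$ with $\Theta(\overline M)=\overline{M'}$ and $\bar\gamma'\circ\Theta=\bar\gamma$ on $\overline M$.
\end{lemma}

\begin{proof}
We construct free points $c_k\in M$ and $c_k'\in M'$, faces $F_k$ of $\bM^{c_k}$ and $F_k'$ of $\bM'^{c_k'}$, and $2^{-k}$-matches $\sigma_k$ from $\bM^{c_k}|F_k$ to $\bM'^{c_k'}|F_k'$. For $k=0$ take all of them empty, which is possible because $\rho<1$.

Let $k$ be even. Choose $m\geq k$ with $c_k\cup F_k\subset H_m$. Since $(v\sd c_k)\cap H_m=(v\cap H_m)\sd c_k$, the set $H_m$ is a face of $\bM^{c_k}$. Put $c_{k+1}=c_k$ and $F_{k+1}=H_m$. Apply the extension property of $\bM'$ with
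$$
\bL=\bM^{c_k}|H_m,\qquad E=F_k,\qquad\sigma=\sigma_k,\qquad n=k,\qquad\epsilon=2^{-k-1}.
$$
This gives $c_{k+1}'$, $F_{k+1}'$ and $\sigma_{k+1}\supset\sigma_k$, with $d(c_k',c_{k+1}')\leq2^{-k}$. For odd $k$, exchange the roles of the two patterns.

The union $\sigma=\bigcup_k\sigma_k$ is a weight-preserving permutation of $\Omega$. The sequences $(c_k)$ and $(c_k')$ are Cauchy in $\I$; call their limits $c$ and $c'$. Define $\Theta\in\A$ by
$$
\Theta(u)=c'\sd\sigma(u\sd c).
$$
Let $u\in M$. For large odd $k$ we have $u\sd c_k\subset F_k$. So $u^k=c_k'\sd\sigma(u\sd c_k)$ belongs to $M'$, and $\rho(\gamma(u),\gamma'(u^k))<2^{-k}$. Since $u^k\to\Theta(u)$, we get $\Theta(u)\in\overline{M'}$ and $\bar\gamma'(\Theta(u))=\gamma(u)$. Symmetrically, $\Theta^{-1}(M')\subset\overline M$. The lemma follows by continuity.
\end{proof}

For a saturated $y$-pattern $\bM$ and a word $s$ of length $n$, define the closed set
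$$
\Phi(s)=\overline{\{\gamma(u)y\mid u\in M,\ u|n=s\}}\subset Y.
$$
Put $M^*=\bar\gamma^{-1}(G)\subset\overline M$. The map $b\mapsto\bar\gamma(b)y$ is continuous on $M^*$, the set $M$ is dense in $M^*$, and $b\mapsto b|n$ is locally constant. Hence
\begin{equation}\label{Phi}
\Phi(s)=\overline{\{\bar\gamma(b)y\mid b\in M^*,\ b|n=s\}}.
\end{equation}

\begin{lemma}\label{recover}
Let $\bM$ be a saturated $y$-pattern.
\begin{enumerate}
\item $\overline M=\{b\in\I\mid\Phi(b|n)\neq\emptyset\text{ for all }n\geq1\}$.
\item For comeager many $b\in\overline M$, the set $\bigcap_n\Phi(b|n)$ consists of exactly one point, and this point lies in $Gy$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The inclusion from left to right holds because $b\mapsto b|n$ is locally constant. Let $b$ belong to the right-hand side. Given $m$, choose $n\geq1$ with $H_m\subset\{0,\dots,n-1\}\times\N$, and $u\in M$ with $u|n=b|n$. Then $b\cap H_m=u\cap H_m\in M$. These points converge to $b$.

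(2) Since $G$ is Polish, it is a $G_\delta$ subset of $\overline G$. So $M^*$ is a dense $G_\delta$ subset of $\overline M$. For $b\in M^*$ the intersection contains $\bar\gamma(b)y$, by (\ref{Phi}). It remains to show that, for each $\delta>0$, the open set
$$
R_\delta=\{b\in\overline M\mid\exists n\ \operatorname{diam}\Phi(b|n)\leq\delta\}
$$
is dense in $\overline M$. We may assume $\operatorname{diam}Y>\delta$.

Fix $u\in M$ and $n\in\N$. Choose $m$ with $u\subset H_m$, and $U\in\mathcal B$ of diameter at most $\delta$ with $\gamma(u)y\in U$. Form $\bL$ from $\bM|H_m$ by adding one coordinate $j$, of weight $2^{-n}$ and tag $U$, and one point $u\cup\{j\}$, with label $\gamma(u)$. Then $\bL$ is a finite $y$-pattern with face $H_m$.

Apply the extension property with $c=\emptyset$, $E=F=H_m$ and $\sigma={\rm id}$. We obtain
$$
p=c^+\sd(u\cup\{\sigma^+(j)\})\in M,\qquad d(p,u)\leq2^{1-n}.
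$$
The coordinate $\sigma^+(j)$ has tag $U\neq Y$, so it is not in $c^+$. Thus it lies in $p$, and therefore in every $v\in M$ with $v|(n+1)=p|(n+1)$. By (P2), $\Phi(p|(n+1))\subset\overline U$. So $p\in R_\delta$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{color}]
Let $\Phi_y$ be the function $\Phi$ of the pattern $\bM_y$. Enumerate $\mathcal B=\{U_k\}_{k\geq1}$ and put
$$
\beta_y(s)=1+\sum\{3^{-k}\mid\Phi_y(s)\cap U_k\neq\emptyset\}.
$$
The number $\beta_y(s)$ determines the closed set $\Phi_y(s)$. By Lemma \ref{exist}, the map $y\mapsto\beta_y$ is Borel.

Suppose $y'=gy$. Since $\rho$ is right-invariant, multiplying labels on the right by $g$ turns $y'$-patterns bijectively into $y$-patterns and preserves matches. So it turns $\bM_{y'}$ into a saturated $y$-pattern, whose function $\Phi$ is still $\Phi_{y'}$. Lemma \ref{unique} and (\ref{Phi}) give $\Theta\in\A$ with $\Phi_{y'}\circ\Theta=\Phi_y$. Hence $\beta_y\sim\beta_{y'}$.

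Conversely, suppose $\Phi_{y'}\circ\Theta=\Phi_y$ for some $\Theta\in\A$. By Lemma \ref{recover}(1), $\Theta$ restricts to an isometry from $\overline{M_y}$ onto $\overline{M_{y'}}$. By the Baire category theorem, there is $b\in\overline{M_y}$ such that $b$ and $\Theta(b)$ satisfy Lemma \ref{recover}(2) for $y$ and $y'$ respectively. The single point of
$$
\bigcap_n\Phi_y(b|n)=\bigcap_n\Phi_{y'}(\Theta(b)|n)
$$
lies in both $Gy$ and $Gy'$.
\end{proof}

\section{A quadratic coboundary has zero symbol}\label{sec:quad}

We use the notation of Section \ref{sec:gauss}. For $v\in\cH_{\mathbb C}$, let $P(v)$ be the operator $\langle\,\cdot\,,v\rangle v$. A \textbf{quadratic cocycle} is an expression
$$
\varphi=\sum_{j=1}^rm_jZ(f_j)^2+Z(\zeta)\qquad(m_j\in\mathbb Z,\ f_j,\zeta\in\cK).
$$
Its \textbf{linear part} is $\zeta$, and its \textbf{symbol} is the operator-valued function $z\mapsto\sum_jm_jP(f_j(z))$. It defines a unitary operator on $L^2(B)$ by
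$$
U_\varphi F=e^{i\varphi}\cdot(F\circ T_0).
$$

\begin{lemma}\label{cocycle}
Let $\varphi$ be a quadratic cocycle with linear part $\zeta$.
\begin{enumerate}
\item If the symbol is nonzero on a set of positive $\nu$-measure, then for all $f,g\in\cK$,
$$
\langle U_\varphi^ne^{iZ(f)},e^{iZ(g)}\rangle=O(n^{-1/4})\qquad(n\to\infty).
$$
\item If $U_\varphi$ fixes a nonzero vector, then the symbol vanishes $\nu$-almost everywhere and $\zeta(z)/(z-1)$ is square integrable with respect to $\nu$.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix $f,g\in\cK$. The inner product in (1) equals
$$
\kappa_n=\mathbb E\exp i\Big(\sum_{k<n}\sum_jm_jZ(V^kf_j)^2+Z(b_n)\Big),\qquad b_n=\sum_{k<n}V^k\zeta+V^nf-g.
$$
Consider the finite rank self-adjoint operator $A_n=\sum_{k<n}\sum_jm_j\langle\,\cdot\,,V^kf_j\rangle V^kf_j$ on $\cK$. Diagonalize it on the span of $b_n$ and the $V^kf_j$. The sum in the exponent becomes $\sum_l(\lambda_lZ_l^2+b_{n,l}Z_l)$. Here the $Z_l$ are independent standard Gaussian variables, $\sum_l\lambda_l^2=\|A_n\|_{\rm HS}^2$ and $\sum_lb_{n,l}^2=\|b_n\|^2$.

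For real $\lambda$ and $b$, the Gaussian integral gives
$$
\big|\mathbb E\,e^{i(\lambda Z_l^2+bZ_l)}\big|=(1+4\lambda^2)^{-1/4}\exp\Big(-\frac{b^2}{2(1+4\lambda^2)}\Big).
$$
Taking the product over $l$, we obtain
\begin{equation}\label{bound}
|\kappa_n|\leq D_n^{-1/4}\exp\Big(-\frac{\|b_n\|^2}{2D_n}\Big),\qquad D_n=1+4\|A_n\|_{\rm HS}^2.
\end{equation}

(1) Put $A(z,w)=\sum_jm_j\langle\,\cdot\,,f_j(w)\rangle f_j(z)$, so that $A(z,z)$ is the symbol. The complexification of $A_n$ is the integral operator with kernel $\sum_{k<n}(z\bar w)^kA(z,w)$. Thus
$$
\|A_n\|_{\rm HS}^2=\iint\Big|\sum_{k<n}(z\bar w)^k\Big|^2\,\|A(z,w)\|_{\rm HS}^2\,d\nu(z)\,d\nu(w).
$$
By Lusin's theorem, there are $\delta>0$ and a compact set $C$ with $\nu(C)>0$, on which all $f_j$ are continuous and $\|A(z,z)\|_{\rm HS}\geq2\delta$.

Divide $\T$ into $2n$ arcs $I_l$ of length $\pi/n$. If $n$ is large and $z,w\in C$ lie in the same arc, then $\|A(z,w)\|_{\rm HS}\geq\delta$ and $|\sum_{k<n}(z\bar w)^k|\geq2n/\pi$. By the Cauchy--Schwarz inequality,
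$$
\|A_n\|_{\rm HS}^2\geq\frac{4\delta^2n^2}{\pi^2}\sum_l\nu(C\cap I_l)^2\geq\frac{2\delta^2\nu(C)^2}{\pi^2}\,n.
$$
Now (1) follows from (\ref{bound}).

(2) We show that if either conclusion fails, then $\kappa_n\to0$ for all $f,g$. This means that $U_\varphi^n\to0$ weakly, which excludes a nonzero fixed vector. If the symbol does not vanish almost everywhere, use (1).

Suppose instead that $\psi(z)=\|\zeta(z)\|^2/|z-1|^2$ is not integrable. For every $R>0$, (\ref{rajchman}) gives
$$
\Big\|\sum_{k<n}V^k\zeta\Big\|^2=\int|z^n-1|^2\psi\,d\nu\geq\int|z^n-1|^2\min(\psi,R)\,d\nu\longrightarrow2\int\min(\psi,R)\,d\nu.
$$
Hence $\|b_n\|\to\infty$. Separating the cases $D_n\geq\|b_n\|$ and $D_n<\|b_n\|$ in (\ref{bound}), we get $|\kappa_n|\leq\max(\|b_n\|^{-1/4},e^{-\|b_n\|/2})\to0$.
\end{proof}

\section{Colorings are reducible to mixing transformations}\label{sec:mix}

\begin{theorem}\label{mix}
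There is a continuous map $\beta\mapsto T_\beta$ from $[1,2]^\cS$ to $\Aut(X,\mu)$ such that each $T_\beta$ is mixing of zero entropy, and $T_\beta$ is isomorphic to $T_{\beta'}$ if and only if $\beta\sim\beta'$.
\end{theorem}

\subsection{From colorings to vectors}
By Claim \ref{kernel}, for each $n$ there is a real Hilbert space $\cH_n$ which is the closed span of linearly independent unit vectors $\xi_{n,p}$, $p\in Q$, with
$$
\langle\xi_{n,p},\xi_{n,q}\rangle=\exp(-2^{-n}|p\sd q|).
$$
From now on,
$$
\cH=\mathbb Re_*\oplus\bigoplus_n\cH_n\oplus\ell^2(\cS),\qquad J=\{*\}\sqcup(\N\times Q)\sqcup\cS.
$$
Here $e_*$ is a unit vector, and $(e_s)$ will denote the standard basis of $\ell^2(\cS)$. For a coloring $\beta$, define vectors $\xi^\beta_a\in\cH$, $a\in J$, by
$$
\xi^\beta_*=\tfrac12e_*,\qquad\xi^\beta_{(n,p)}=\xi_{n,p},\qquad\xi^\beta_s=\beta(s)e_s+\sum_{n<|s|}\xi_{n,s_n},
$$
where $|s|$ is the length of $s$. These vectors are linearly independent, and all their inner products are nonnegative.

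\begin{claim}\label{gram}
Let $\pi$ be a permutation of $J$ with $\langle\xi^{\beta'}_{\pi a},\xi^{\beta'}_{\pi b}\rangle=\langle\xi^\beta_a,\xi^\beta_b\rangle$ for all $a,b$. Then $\pi(*)=*$, and there are bijective isometries $\theta_n$ of $Q$ such that
$$
\pi(n,p)=(n,\theta_n(p)),\qquad\pi(s)=(\theta_n(s_n))_{n<|s|},\qquad\beta'(\pi(s))=\beta(s).
$$
\end{claim}
\begin{proof}
The three kinds of vectors have squared norms $1/4$, $1$ and $\beta(s)^2+|s|\geq2$. So $\pi$ preserves the three parts of $J$.

Two vectors $\xi_{n,p}$ and $\xi_{n',q}$ are orthogonal exactly when $n\neq n'$. The largest inner product of two distinct vectors $\xi_{n,p},\xi_{n,q}$ is $\exp(-2^{-n})$, which determines $n$. Hence $\pi$ maps each $\{n\}\times Q$ onto itself, and it does so by an isometry $\theta_n$.

Next, $\langle\xi^\beta_s,\xi_{n,p}\rangle=1$ exactly when $n<|s|$ and $p=s_n$. This identifies $\pi(s)$. Comparing norms gives $\beta'(\pi(s))=\beta(s)$.
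\end{proof}

\subsection{From vectors to transformations}
The sets $C_n=\{z\in\T\mid2^{-n-1}<|z-1|\leq2^{-n}\}$ are disjoint, invariant under conjugation, and of positive $\nu$-measure. Define
$$
\eta(z)=\sum_n\nu(C_n)^{-1/2}\,1_{C_n}(z)\,\xi_{n,\emptyset},\qquad\zeta(z)=(z-1)\eta(z).
$$
The function $\eta$ is not square integrable. However, $\|\zeta\|^2\leq\sum_n4^{-n}$, and so $\zeta\in\cK$. Put
$$
\varphi^\beta_a=Z(\xi^\beta_a)^2\quad(a\neq*),\qquad\varphi^\beta_*=Z(\tfrac12e_*)^2+Z(\zeta).
$$
Let $X=B\times\T^J$, with the product of the Gaussian and Haar measures, and define
$$
T_\beta(\omega,t)=\Big(T_0\omega,\big(e^{i\varphi^\beta_a(\omega)}t_a\big)_{a\in J}\Big).
$$

For a finitely supported $m\in\mathbb Z^J$, write $\chi_m(t)=\prod_at_a^{m_a}$ and $\varphi^\beta_m=\sum_am_a\varphi^\beta_a$. Then $L^2(X)=\bigoplus_mL^2(B)\chi_m$ and
\begin{equation}\label{koopman}
(F\chi_m)\circ T_\beta=(U_{\varphi^\beta_m}F)\,\chi_m\qquad(F\in L^2(B)).
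\end{equation}
Each $\varphi^\beta_m$ depends continuously in measure on $\beta$, so $\beta\mapsto T_\beta$ is continuous.

The symbol of $\varphi^\beta_m$ is the constant operator $\sum_am_aP(\xi^\beta_a)$. By linear independence, its rank is the number of nonzero entries of $m$.

\begin{lemma}\label{chaos}
The transformation $T_\beta$ is mixing and has zero entropy. A function in $L^2(X)$ has spectral measure absolutely continuous with respect to $\nu$ if and only if it belongs to the first chaos of $B$.
\end{lemma}
\begin{proof}
The following functions span a dense subspace of $L^2(X)$: the constants, the elements of the chaoses of $B$, and the functions $e^{iZ(f)}\chi_m$ with $f\in\cK$ and $m\neq0$. By (\ref{koopman}) and Lemma \ref{cocycle}(1), the spectral measure of $e^{iZ(f)}\chi_m$ has Fourier coefficients $O(|n|^{-1/4})$. On the $r$-th chaos, spectral measures are absolutely continuous with respect to $\nu^{*r}$, so their Fourier coefficients also tend to zero. Hence $T_\beta$ is mixing.

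Functions in the first chaos have spectral measures absolutely continuous with respect to $\nu$. All the other functions in our list have spectral measures singular to $\nu$, by Lemma \ref{riesz} and because $\nu$ is atomless. This proves the last assertion.

Since $\nu$ is singular and the first chaos generates $B$, (E1) shows that $T_0$ has zero entropy. By (E2), so does $T_\beta$.
\end{proof}

\begin{lemma}\label{forward}
If $\beta\sim\beta'$, then $T_\beta$ and $T_{\beta'}$ are isomorphic.
\end{lemma}
\begin{proof}
Let $\beta'\circ\Theta=\beta$ with $\Theta=(\theta_n)\in\A$. Let $\pi$ be the permutation of $J$ given by $\pi(*)=*$, $\pi(n,p)=(n,\theta_n(p))$ and $\pi(s)=\Theta(s)$. The formulas
$$
Oe_*=e_*,\qquad O\xi_{n,p}=\xi_{n,\theta_n(p)},\qquad Oe_s=e_{\Theta(s)}
$$
define an orthogonal operator on $\cH$ with $O\xi^\beta_a=\xi^{\beta'}_{\pi a}$. Let $O$ act pointwise on $\cH_{\mathbb C}$-valued functions. On $\cK$ it then commutes with $V$.

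The function $k=O\eta-\eta$ belongs to $\cK$, since by (\ref{summable})
$$
\|k\|^2=\sum_n\big(2-2\exp(-2^{-n}|\theta_n(\emptyset)|)\big)<\infty.
$$
Moreover, $O\zeta-\zeta=Vk-k$. Therefore
$$
\varphi^\beta_a\circ\tilde O=\varphi^{\beta'}_{\pi a}\quad(a\neq*),\qquad\varphi^\beta_*\circ\tilde O=\varphi^{\beta'}_*+Z(k)\circ T_0-Z(k).
$$
Define $S(\omega,t)=(\tilde O\omega,t')$, where $t'_a=t_{\pi a}$ for $a\neq*$ and $t'_*=e^{iZ(k)(\omega)}t_*$. Then $S\in\Aut(X,\mu)$, and the identities above say that $ST_{\beta'}=T_\beta S$.
\end{proof}

\begin{lemma}\label{backward}
If $T_\beta$ and $T_{\beta'}$ are isomorphic, then $\beta\sim\beta'$.
\end{lemma}
\begin{proof}
Suppose $ST_{\beta'}=T_\beta S$. The operator $U_S$ preserves spectral measures and real-valued functions. By Lemma \ref{chaos}, it maps $Z(\cK)$ onto itself. So
$$
Z(f)\circ S=Z(Of)\qquad(f\in\cK)
$$
for an orthogonal operator $O$ which commutes with $V$. The complexification of $O$ commutes with multiplication by $z$, hence with $L^\infty(\nu)$, so it is decomposable. That is, $(Of)(z)=O_zf(z)$ for a measurable family of unitary operators $O_z$ on $\cH_{\mathbb C}$.

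\begin{claim}\label{permute}
There is a permutation $\pi$ of $J$ such that, for almost every $z$ and every $a\in J$,
$$
O_z\xi^\beta_a=\lambda_a(z)\,\xi^{\beta'}_{\pi a}\quad\text{with }|\lambda_a(z)|=1.
$$
Moreover, for every $a$, the operator $U_\psi$ with $\psi=\varphi^{\beta'}_{\pi a}-\varphi^\beta_a\circ S$ fixes a nonzero vector.
\end{claim}
\begin{proof}
Fix $a\in J$. The function $\varphi^\beta_a\circ S$ is a quadratic cocycle on $B$. It equals $Z(O\xi^\beta_a)^2$, with the additional term $Z(O\zeta)$ if $a=*$. Regard $t_a$ as a function on $X$. Then
$$
(t_a\circ S)\circ T_{\beta'}=e^{i\varphi^\beta_a\circ S}\,(t_a\circ S).
$$
Expand $t_a\circ S=\sum_mF_m\chi_m$ and choose $m$ with $F_m\neq0$. Comparing coefficients of $\chi_m$ by (\ref{koopman}), we see that $F_m$ is fixed by $U_\psi$, where $\psi=\varphi^{\beta'}_m-\varphi^\beta_a\circ S$. By Lemma \ref{cocycle}(2),
$$
P(O_z\xi^\beta_a)=\sum_bm_bP(\xi^{\beta'}_b)\qquad\text{for almost every }z.
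$$
The left-hand side is positive and has rank one. So $m$ has exactly one nonzero entry, say $k_a\geq1$ at the index $\pi a$. Thus $P(O_z\xi^\beta_a)=k_aP(\xi^{\beta'}_{\pi a})$.

The same argument for $S^{-1}$ gives $P(O_z^{-1}\xi^{\beta'}_b)=k'_bP(\xi^\beta_{\pi'b})$, with integers $k'_b\geq1$. Combining the two identities,
$$
P(\xi^\beta_a)=k_ak'_{\pi a}P(\xi^\beta_{\pi'\pi a}).
$$
By linear independence, $\pi'\pi a=a$ and $k_a=1$. Symmetrically, $\pi\pi'$ is the identity. So $\pi$ is a permutation, $\varphi^{\beta'}_m=\varphi^{\beta'}_{\pi a}$ and $P(O_z\xi^\beta_a)=P(\xi^{\beta'}_{\pi a})$. This gives both assertions.
\end{proof}

Since $O_z$ is unitary and all our inner products are nonnegative, $\pi$ satisfies the hypothesis of Claim \ref{gram}. Let $\theta_n$ be the isometries given by that claim. It remains to check (\ref{summable}).

Apply the second assertion of Claim \ref{permute} to $a=*=\pi(*)$. The linear part of $\psi$ is $\zeta-O\zeta$. By Lemma \ref{cocycle}(2), the function $\eta(z)-O_z\eta(z)$ is square integrable. For almost every $z$,
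$$
\|\xi_{n,\emptyset}-O_z\xi_{n,\emptyset}\|^2=\|\xi_{n,\emptyset}-\lambda_{(n,\emptyset)}(z)\,\xi_{n,\theta_n(\emptyset)}\|^2\geq2-2\exp(-2^{-n}|\theta_n(\emptyset)|).
$$
Averaging over $C_n$ and summing over $n$, we get
$$
\sum_n\big(1-\exp(-2^{-n}|\theta_n(\emptyset)|)\big)<\infty.
$$
This implies (\ref{summable}). So $\Theta=(\theta_n)\in\A$ and $\beta'\circ\Theta=\beta$.
\end{proof}

Lemmas \ref{chaos}, \ref{forward} and \ref{backward} prove Theorem \ref{mix}.

\begin{proof}[Proof of Theorem \ref{main}]
The mixing transformations of entropy $h$ form a conjugacy-invariant Borel subset of $\Aut(X,\mu)$. So isomorphism on this set is an orbit equivalence relation. The same is true of the ergodic transformations and of $\Aut(X,\mu)$ itself.

For $h=0$, completeness follows by composing the reductions of Theorems \ref{color} and \ref{mix}. For $h>0$, fix a Bernoulli shift $R$ of entropy $h$ and use $\beta\mapsto T_\beta\times R$. These products are mixing of entropy $h$. By (E3), two of them are isomorphic exactly when the corresponding transformations $T_\beta$ are. The same maps show completeness for the two larger classes.
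\end{proof}

\begin{remark}
All the $T_\beta$ have the atomless factor $T_0$. Ergodic transformations with a common atomless factor are adjacent in the unbalanced graph \cite[Theorem 7.6]{Peng}. So isomorphism is already complete on a single clique of that graph. Our examples have a nontrivial Pinsker factor and are not constructed on manifolds, so the argument does not decide completeness for $K$-automorphisms or for diffeomorphisms.
\end{remark}

\section{An answer to Question \ref{Q}}

\begin{proof}[Proof of Theorem \ref{quot}]
Let $G$ be a Polish group. Apply Section \ref{sec:color} to its action on a one-point space, and let $\bM$ be the saturated pattern of Lemma \ref{exist}. Right translations of $G$ extend to isometries of $\overline G$. Give the isometry group ${\rm Iso}(\I)$ the Polish topology of pointwise convergence, and put
$$
\Gamma=\{(\Theta,g)\in{\rm Iso}(\I)\times G\mid\Theta(\overline M)=\overline M\text{ and }\bar\gamma(\Theta(b))=\bar\gamma(b)g^{-1}\text{ for all }b\in\overline M\}.
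$$
This is a subgroup. It is closed, because the last condition only has to be checked for $b\in M$.

For every $g\in G$, the pattern obtained from $\bM$ by replacing $\gamma(u)$ with $\gamma(u)g$ is saturated. Lemma \ref{unique} therefore gives $\Theta$ with $(\Theta,g)\in\Gamma$. So the projection $\Gamma\to G$ is onto. By the open mapping theorem for Polish groups, $G$ is a topological quotient of $\Gamma$.

For $(\Theta,g)\in\Gamma$ we have $\bar\gamma(\Theta(\emptyset))=g^{-1}$, and hence $\rho(g^{-1},1_G)\leq d(\Theta(\emptyset),\emptyset)$. So the projection $\Gamma\to{\rm Iso}(\I)$ is an embedding of topological groups.

By Claim \ref{kernel} and continuity, the kernel $e^{-d}$ is positive semidefinite on $\I$. Thus there is a separable Hilbert space which is the closed span of vectors $\xi_u$, $u\in\I$, with $\langle\xi_u,\xi_v\rangle=e^{-d(u,v)}$. Each isometry $\Theta$ induces the unitary operator $\xi_u\mapsto\xi_{\Theta(u)}$. Since $\|\xi_u-\xi_v\|^2=2-2e^{-d(u,v)}$, this embeds ${\rm Iso}(\I)$ as a topological group in $U(\ell^2)$ with the strong operator topology. The image of $\Gamma$ is a Polish subgroup of $U(\ell^2)$, so it is closed.
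\end{proof}

\end{document}
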